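\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\C{\mathbf C}\def\F{\mathbf F}
\def\A{\mathbf A}\def\G{\mathbb G}\def\P{\mathbb P}\def\U{\mathbb U}
\def\O{\mathscr O}\def\m{\mathfrak m}\def\Qb{\overline{\Q}}
\def\tA{\widetilde{\A}}\def\Am{\mathbb A^-}\def\wH{\widehat H}
\def\bmu{\boldsymbol\mu}\def\e{\mathbf e}\def\z{\mathbf z}
\def\W{\mathscr W}\def\ZZ{\mathscr Z}\def\NN{\mathscr N}\def\MM{\mathscr M}
\def\wot{\widehat\otimes}\def\dia#1{\langle#1\rangle}\def\ip{[\tfrac1p]}
\def\res{\operatorname{res}}\def\Hom{\operatorname{Hom}}
\def\Wh{\operatorname{Wh}}\def\cyc{\operatorname{cyc}}
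\def\loc{\operatorname{loc}}\def\HT{\operatorname{HT}}
\def\Iw{\mathrm{Iw}}\def\zK{\z_{\mathrm{Kato}}}
\def\pt{\smallskip\noindent$\bullet$ }

\begin{document}
\title[Completed cohomology and a $q$-expansion principle]
{Factorisation of completed cohomology and of the Beilinson--Kato system
by a $q$-expansion principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colmez and Wang factorised the completed cohomology of the modular tower and
deduced that the Beilinson--Kato system is a product of two modular symbols
$(0,\infty)$. We give a short proof of both results, with integral coefficients
and for every non-Eisenstein ideal. The Kirillov functional is defined by Kummer
theory at the cusp. Its injectivity is a count: a class in its kernel would give
exponentially many modular functions with integral expansions, and there are
only polynomially many.
\end{abstract}
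\maketitle

\section*{Introduction}

This paper comes from the observation that the most delicate step of
\cite{CW}, the injectivity of a Kirillov model, is a statement about the
denominators of modular functions. Seen in this way it has an elementary proof,
which is indifferent to the behaviour of the Galois representation at $p$.

\subsection{The factorisation of completed cohomology}
Let $L/\Q_p$ be finite, with ring of integers $\O$, uniformiser $\varpi$ and
residue field $k_L$. Let $\G=\mathbf{GL}_2$. Write $\wH$ for the $p$-adic
completion of $\varinjlim_MH^1(Y(M)_{\Qb},\O)$ and, for $N$ prime to $p$, write
$\wH(N)$ for the same object formed with the levels $Np^n$. Let $S$ be the set of
primes dividing $Np$. Fix a non-Eisenstein maximal ideal $\m$ of the Hecke
algebra of $\wH(N)$, with residue field $k_L$. Let $T$ be the localised algebra,
$\rho$ its Galois representation, and $\rho^\diamond=\Hom_T(\rho,T)$.

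Let $H^1[\rho]\subset\wH$ be the $\G(\A_f)$-module generated by $\wH(N)_\m$, and
let $\Pi(\rho^\diamond)$ be the representation of $\G(\A_f)$ given by the local
Langlands correspondences in families (\S\,\ref{fam}). The modules $H^1[\rho]$ and
$\rho\otimes_T\Pi(\rho^\diamond)$ carry canonical linear forms $\kappa_H$ and
$\kappa_\Pi$, with values in the same module of periods.

\begin{theo}\label{A}
For every $p$ and every non-Eisenstein $\m$, there is a unique isomorphism of
$T[G_\Q\times\G(\A_f)]$-modules
$$\iota:\rho\otimes_T\Pi(\rho^\diamond)\overset\sim\longrightarrow H^1[\rho]
\qquad\text{such that}\qquad\kappa_H\circ\iota=\kappa_\Pi .$$
\end{theo}

\begin{rema}
(i) This is \cite[th.\,0.2]{CW}. There $p$ has to be inverted when
$\overline\rho|_{G_{\Q_p}}$ is scalar, and when it is irreducible and $p=2$. The
existence of a factorisation is due to Emerton \cite{E2}, under conditions on
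$\overline\rho|_{G_{\Q_p}}$; see also \cite{JNW}.

(ii) Prop.\,\ref{HT} expresses $\kappa_H$, in every weight, through
$q$-expansions. This gives the normalisation of $\iota$ at classical points
imposed in \cite[chap.\,13]{CW}. We have not compared our sign conventions with
theirs.
\end{rema}

\subsection{The factorisation of the Beilinson--Kato system}
Now let $p\ne2$. Put $\Lambda=\Z_p[[\mathrm{Gal}(\Q(\bmu_{p^\infty})/\Q)]]$ and
$H^1_\Iw(V)=H^1(G_{\Q,S},\Lambda\wot V)$. Let $\Pi_S$ be the $S$-part of
$\Pi(\rho^\diamond)$. Through $\iota$, the path from $0$ to $\infty$ gives two
objects,
$$(0,\infty)\in\rho^\diamond\otimes_T\Pi_S^*,\qquad
(0,\infty)_{\rho,p}:\rho\to H^1(G_{\Q_p},\Lambda\wot\rho(1)),$$
and the Beilinson--Kato elements give a class
$\zK^{c,d}\in H^1_\Iw(\rho^\diamond(1)\wot_T\Pi_S^*)$ (see \S\,\ref{symb}). Put
$$B^{c,d}=\big(c^2-\mathrm{diag}(c,1)\big)\big(d^2-\mathrm{diag}(1,d)\big),
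\qquad B_\infty=\tfrac12\big(1+\mathrm{diag}(-1,1)\big).$$
The dual $\rho^\diamond$ is a family of the same kind as $\rho$.

\begin{theo}\label{B}
Let $p\neq2$ and let $\m$ be non-Eisenstein.

{\rm(i)} There is a unique $T$-linear map $\z_\rho:\rho\to H^1_\Iw(\rho(1))$ with
$\loc_p\circ\,\z_\rho=(0,\infty)_{\rho,p}$.

{\rm(ii)} At every classical point, $\z_\rho$ specialises to Kato's zeta map with
the Euler factors at $S$ removed.

{\rm(iii)} We have
$\zK^{c,d}=(\z_{\rho^\diamond}\otimes1)\big(B_\infty B^{c,d}(0,\infty)\big)$.
In particular $\loc_p\zK^{c,d}$ is the product of $B_\infty B^{c,d}(0,\infty)$
and $(0,\infty)_{\rho^\diamond,p}$.
\end{theo}

\begin{rema}
(i) These are \cite[th.\,0.10, 0.12, 0.14]{CW}, proved there for generic $\m$;
the $\rho_T$ of those statements is our $\rho^\diamond(1)$. Nakamura \cite{Na}
constructed $\z_\rho$ and proved (ii) for $p\ge5$ under conditions on
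$\overline\rho|_{G_{\Q_p}}$.

(ii) The definition of $(0,\infty)_{\rho,p}$ involves one universal sign, which
depends on conventions. We fix it by the requirement that (i) hold, and do not
compute it.
\end{rema}

\subsection{The method}
The plan for th.\,\ref{A} is that of \cite{CW}: the norm on each side can be read
off from $\kappa$, and the two sides have a common dense subspace. The steps are
carried out differently.

\pt $\kappa_H$ is a Witt component of the $q$-expansion of a Kummer class. This
replaces the cohomology of perfectoid balls \cite[chap.\,8--9]{CW}.

\pt One Diophantine count shows that $\kappa_H$ computes the norm. This replaces
the two arguments of \cite[chap.\,10--11]{CW}, which use finite flat group
schemes, mod $p$ multiplicity one, Sen theory and results of Pan.

\pt The dense subspaces are matched in weight two by a multiplicity one argument.
The reciprocity laws of \cite[chap.\,8, 13]{CW} are not needed, nor is any
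theorem $R=T$.

\pt Th.\,\ref{B} then follows by one Weierstrass division. This replaces the
Poitou--Tate arguments and the removal of poles in \cite[chap.\,15, 17]{CW}.

\begin{rema}
(i) The count uses the method of Calegari, Dimitrov and Tang \cite{CDT}, who
build on Ihara, Andr\'e and Bost. The universal covering of
$\C\smallsetminus\bmu_n$ and the idea of raising the level of a putative
counterexample are theirs. Their theorem on unbounded denominators would serve
our purpose, but we do not use it. Kummer theory makes the lower bound
exponential, so a crude upper bound suffices, and we prove one. Their theorem is
applied to rational torsion on modular Jacobians in \cite{RT}.

(ii) Lemma~\ref{dense} uses a congruence between types, as in \cite{EP}. The use
of crystabelline points follows \cite{E2}. The link between Kummer classes and
the Hodge--Tate map goes back to Coleman \cite{Co}. The use of Manin's theorem to
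construct zeta maps comes from \cite{Ka,FK,Na}. The computation in
prop.\,\ref{local} is the weight two case of one made in \cite{Zh} and \cite{CW}.

(iii) Like \cite{CW}, we take as known the construction of the local
correspondences and Kato's theorems on a single modular form. The statements we
need are recalled in \S\S\,\ref{fam} and~\ref{symb}. No result of \cite{CW} is
used.
\end{rema}

\subsection{What is where}
Part 1 fixes notation (\S\,\ref{prel}) and treats the local side
(\S\,\ref{fam}). Part 2 defines $\kappa_H$ (\S\,\ref{kum}), shows that it computes
the norm (\S\,\ref{qexp}) and proves th.\,\ref{A} (\S\,\ref{fact}). Part 3 recalls
Kato's results (\S\,\ref{symb}) and proves th.\,\ref{B} (\S\,\ref{glue}).

\part{Local Langlands correspondences}

\section{Preliminaries}\label{prel}
In this section we fix conventions, single out a dense set of classical points,
and introduce the module of periods.

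\subsection{Notation}
Let $\A^p$ be the ring of finite ad\`eles away from $p$. Put
$\dia a=\mathrm{diag}(a,1)$ and
$n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$. Let $\U$ be the
group of the $n(b)$, and $\P$ the group generated by $\U$ and the $\dia a$. Let
$K(N)\subset\G(\A^p)$ be the principal congruence subgroup of level $N$. Let
$\cyc:G_\Q\to\widehat\Z^*$ be the cyclotomic character, and $a\mapsto\sigma_a$ its
inverse on $G_\Q^{\rm ab}$. We embed $\Qb$ in $\C$ and in $C=\C_p$. Let $\e$ be the
character of $\A_f$ with $\e(b)=e^{-2\pi ib}$ for $b\in\Q$. A separated
torsion-free $\O$-module is given the norm for which it is the unit ball.

On modular functions, $\gamma\in\G(\Q)_+$ acts by $f\mapsto f\circ\gamma^{-1}$, and
$\dia a$, for $a\in\widehat\Z^*$, acts by $\sigma_a$ on Fourier coefficients. The
\emph{neutral component} $X(M)^0$ of $X(M)_{\Qb}$ is the one uniformised by the
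upper half-plane. For $\sigma\in G_\Q$, the element
$\tilde\sigma=(\sigma,\dia{\cyc\sigma})$ preserves $X(M)^0$ and acts by $\sigma$ on
$q$-expansions.

\subsection{Classical points}
We use the following standard facts (see \cite{E1}).

\pt The cohomology of the cusps is Eisenstein, and so are the kernels of the
pull-back maps mod $\varpi$. So for $N\mid N'$ the module $\wH(N')_\m$ is saturated
in $\wH$, agrees with its compactly supported version, and has reduction
$\varinjlim_nH^1(X(N'p^n)_{\Qb},k_L)_\m$. It is an admissible representation of
$\G(\Q_p)$.

\pt The ring $T$ is noetherian, reduced, $\O$-flat and topologically generated by
traces. Hence $\O[G_\Q]$ has dense image in $\mathrm{End}_T(\rho)$.

\pt A closed point $x$ of $\operatorname{Spec}T\ip$, with residue field $L_x$, is
\emph{classical} if it occurs in the locally algebraic vectors of $H^1[\rho]\ip$.
Its contribution is then $\rho_x\otimes_{L_x}\pi_x^{\rm alg}$. (Every $x$ with
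$\rho_x$ modular of weight $\ge2$, up to Tate twist, does occur: the existence of
$K(N)$-fixed vectors at $\ell\mid N$ depends only on the action of wild inertia,
which $\overline\rho$ determines.)

\pt We say that $x$ has \emph{weight two} if it occurs in the smooth vectors. Its
contribution is then written $H_x=\rho_x\otimes_{L_x}\pi_x$. The dual $\rho_x^*$
has Hodge--Tate weights $0,1$, and $\pi_{x,\ell}$ corresponds to its
Weil--Deligne representation for every $\ell$, including $p$ \cite{Ca,Sa}.

\smallskip
Let $\ZZ$ be the set of weight two points $x$ such that $\rho_x|_{G_{\Q_p}}$ is
absolutely irreducible and $\pi_{x,p}$ is induced from two characters with
ramified ratio.

\begin{lemm}\label{dense}
The sum of the $H_x^{K(N)}$, for $x\in\ZZ$, is dense in $\wH(N)_\m\ip$. In
particular $T$ injects into $\prod_{x\in\ZZ}L_x$.
\end{lemm}
\begin{proof}
We may assume that $L$ contains $\zeta_p$. For $\beta\in\mathbf M_2(\F_p)$ and
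$n\ge2$, consider the character
$\theta_\beta(1+p^nX)=\zeta_p^{\operatorname{tr}\beta X}$ of
$1+p^n\mathbf M_2(\Z_p)$. It is trivial mod $\varpi$. As $Y(Np^n)$ is affine, every
class in $H^1(Y(Np^n)_{\Qb},k_L)$ lifts to a class with coefficients in
$\O(\theta_\beta)$. In level $Np^{n+1}$, this lift is an eigenvector for
$1+p^n\mathbf M_2(\Z_p)$ with character $\theta_{\pm\beta}$. So for fixed $\beta$
and varying $n$, such eigenvectors span a dense submodule of $\wH(N)_\m$.

An irreducible representation containing $\theta_\beta$ is supercuspidal if the
characteristic polynomial of $\beta$ is irreducible. It is induced from
characters with ramified ratio if that polynomial has two distinct roots in
$\F_p$ \cite[\S\,14]{BH}. Thus the sums $H_{\rm sc}$ and $H_{\rm ps}$ of the
$H_x^{K(N)}$ of these two kinds are both dense.

Let $I\subset T$ be the ideal of the locus where $\rho_x|_{G_{\Q_p}}$ is not
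absolutely irreducible. It vanishes at no supercuspidal point, so
$I\cdot\wH(N)_\m\ip$ contains $H_{\rm sc}$ and is dense. Hence $I\cdot H_{\rm ps}$
is dense, and this is the sum in the statement.
\end{proof}

\subsection{The module $\Am$}\label{per}
Put $\tA=W(C^\flat)$, $\tA^+=W(\O_{C^\flat})$ and $\tA^-=\tA/\tA^+$. Put
$\e^\flat(b)=(\e(b/p^n))_n$, $\varepsilon=\e^\flat(1)$, $t=\log[\varepsilon]$ and
$\nu_n=[\varepsilon^{1/p^n}]-1$. Define
$$\Am=\varprojlim\nolimits_n\tA/\nu_n^{-1}\tA^+ .$$
This is a torsion-free, $p$-adically complete $\tA^+$-module, with an action of
$G_{\Q_p}$ and a bijective Frobenius $\varphi$. The valuation of $\nu_n$ mod $p$
tends to $0$. Hence $\tA^-\to\Am$ is injective mod $p$, and
$\bigcap_n\nu_n^{-1}\tA^+=\tA^+$.

If $y=(y_n)\in\Am$, then $\nu_0y_m\equiv\nu_0y_0$ mod $\tA^+$ for all $m$. It
follows that $y$ is killed by $\nu_0$ exactly when $\nu_0y_0\in\tA^+$. Now
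$\tA^+/(\nu_0/\nu_n)\cong W_n(\O_C)$, the ghost components being
$\mathrm{gh}_j=\theta\circ\varphi^j$ \cite[\S\,3]{BMS}. So division by $\nu_0$ gives
an isomorphism
$$W(\O_C)\cong\varprojlim\nolimits_n\nu_0^{-1}\tA^+/\nu_n^{-1}\tA^+=\Am[\nu_0]$$
onto a saturated submodule of $\Am$.

If $y$ is killed by some $\varphi^r(\nu_0)$, put $\res y=\theta(ty_n)\in C$, for any
$n\geq1$. For $w\in W(\O_C)$ we have $\res\varphi^jw=p^{-j}\mathrm{gh}_j(w)$ if
$j\ge0$, and $\res\varphi^jw=0$ if $j<0$. Therefore \emph{such a $y$ is determined
by the $\res\varphi^jy$, for $j\in\Z$.} Moreover
\begin{equation}\label{res}
\res(\sigma y)=\cyc_p(\sigma)^{-1}\sigma(\res y),\qquad
\res([\e^\flat(b)]y)=\e(b)\res y .
\end{equation}

We call a linear form $\kappa$, with values in $L\otimes\Am$, on a
$G_\Q\times\G(\A_f)$-module a \emph{Kirillov functional} if
\begin{equation}\label{kir}
\kappa(\tilde\sigma v)=\sigma\kappa(v),\qquad\kappa(\dia pv)=\varphi\kappa(v),\qquad
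\kappa(n(b)v)=[\e^\flat(b)]\kappa(v)
\end{equation}
for $\sigma\in G_{\Q_p}$ and $b\in\A_f$. Here $p$ is embedded diagonally in $\A_f^*$.

\begin{lemm}\label{one}
If $x$ has weight two, the Kirillov functionals on $\rho_x\otimes\pi_x$ form an
$L_x$-vector space of dimension at most $1$.
\end{lemm}
\begin{proof}
Since $\pi_x$ is smooth, each value of such a $\kappa$ is killed by some
$\varphi^r(\nu_0)$. By the second relation of \eqref{kir}, $\kappa$ is then
determined by $\res\circ\,\kappa$. For $\gamma\in\rho_x$, the map
$v\mapsto\res\kappa(\gamma\otimes v)$ is a Whittaker functional on $\pi_x$, so it is
determined by its value on the new vector. The new vector is fixed by
$\dia{\widehat\Z^*}$. By \eqref{res}, these values thus define an element of
$(\rho_x^*\otimes C(-1))^{G_{\Q_p}}$, and this space has dimension $1$ over $L_x$.
\end{proof}

\section{The correspondences in families}\label{fam}
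In this section we recall the definition of $\Pi(\rho^\diamond)$, which is that of
\cite[chap.\,3]{CW}, and we construct $\kappa_\Pi$.

\subsection{The case $\ell=p$}
Let $\rho^\vee$ be the Pontryagin dual of $\rho$, and let $V$ run through its finite
Galois-stable $T$-submodules. Let $D(V)$ be the $(\varphi,\Gamma)$-module of $V$. Let
$\widetilde D(V)$ and $\widetilde D^+(V)$ be the invariants of
$\tA\otimes V$ and $\tA^+\otimes V$ under
$\mathrm{Gal}(\Qb_p/\Q_p(\bmu_{p^\infty}))$. On them $n(b)$, $\dia p$ and $\dia a$,
for $a\in\Z_p^*$, act by $[\varepsilon^b]$, $\varphi$ and $\sigma_a$. Colmez's
construction \cite[chap.\,II]{C2}, with central character
$(x|x|)^{-1}\det\rho^\diamond$, gives representations
$$\Pi(V)=(D(V)\boxtimes\mathbf P^1)/(D(V)^\sharp\boxtimes\mathbf P^1)$$
of $\G(\Q_p)$. Put $\Pi_\infty=\varinjlim_V\Pi(V)$, and let $\Pi_p$ be its Tate
module. We use three properties of this construction (see also \cite{CD}).

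\smallskip
(C1) The functor $V\mapsto D(V)\boxtimes\mathbf P^1$ is exact. Applied to the
lattices of $\rho_x^*$, for $x\in\ZZ$, the construction yields the topologically
irreducible Banach representation $\Pi_p(\rho_x^*)$.

(C2) There is a functorial $\P(\Q_p)$-equivariant map $\widetilde D(V)\to\Pi(V)$,
with kernel $\widetilde D^+(V)$. For $x\in\ZZ$, the map
$\widetilde D(\rho_x^*)\to\Pi_p(\rho_x^*)$ is onto
\cite[\S\,IV.2]{C1}, \cite[cor.\,II.2.9]{C2}.

(C3) For $x\in\ZZ$, the smooth vectors of $\Pi_p(\rho_x^*)$ form a copy of
$\pi_{x,p}$ \cite{BB}, \cite[th.\,VI.6.50]{C2}. This is the crystabelline case,
whose proof is local.

\begin{lemm}\label{pip}
{\rm(i)} $\Pi_\infty=\varinjlim\widetilde D(V)/\widetilde D^+(V)$, so that
$\Pi_\infty\subset\tA^-\otimes\rho^\vee$.

{\rm(ii)} The sum of the $\pi_{x,p}$, for $x\in\ZZ$, is dense in $\Pi_p\ip$.
\end{lemm}
\begin{proof}
By lemma~\ref{dense} and Pontryagin duality, $\bigoplus_{\ZZ}\rho_x^*\to\rho^\vee$ is
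onto. By (C1), so is $\bigoplus_{\ZZ}\Pi_p(\rho_x^*)\to\Pi_\infty$. With (C2) this
gives (i). It also shows that $\Pi_\infty$ is divisible, hence equal to
$\Pi_p\ip/\Pi_p$. The vector space $\bigoplus_{\ZZ}\Pi_p(\rho_x^*)$ maps to
$\Pi_p\ip$ and onto this quotient, so its image is dense. Each summand embeds by
(i), and $\pi_{x,p}$ is dense in it by (C1) and (C3).
\end{proof}

Pairing $\rho$ with $\rho^\vee$ and taking Tate modules, we obtain
$\beta:\rho\otimes_T\Pi_p\to\O\otimes\tA^-$. We claim that
\begin{equation}\label{beta}
|m|=\sup\nolimits_{\sigma\in G_\Q}|\beta(\sigma m)|\qquad(m\in\rho\otimes_T\Pi_p).
\end{equation}
Write $m=e_1\otimes v_1+e_2\otimes v_2$ in a basis of $\rho$, and suppose that
$\beta(\sigma m)\equiv0$ mod $\varpi$ for all $\sigma$. Since $\O[G_\Q]$ is dense in
$\mathrm{End}_T(\rho)$, we get $\beta(\gamma\otimes v_i)\equiv0$ for all
$\gamma\in\rho$. By lemma~\ref{pip}\,(i), $v_i\in\varpi\Pi_p$, as required.

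\subsection{The case $\ell\neq p$}
Let $\mathscr R$ be the ring generated over $\Z$ by the roots of unity of order
prime to $p$. For a $T$-module $Y$, let $\Wh(Y)$ be the module of functions
$w:\G(\A^p)\to\mathscr R\otimes Y$ that are smooth under right translation and
satisfy
$$w(n(b)g)=\e(b)w(g),\qquad w(\dia ag)=\sigma_aw(g)\qquad
(b\in\A^p,\ a\in\textstyle\prod_{\ell\neq p}\Z_\ell^*).$$
The correspondence in families (\cite{EH,HM}, or its variant in \cite{CW}) is a
$T[\G(\Q_\ell)]$-module $\W_\ell$ of $T$-valued functions of this kind on
$\G(\Q_\ell)$. We use only the following properties, which belong to its
definition; the choice of $\W_\ell$ is otherwise irrelevant.

\smallskip
(W1) The invariants of $\W_\ell$ under an open subgroup are finitely generated
over $T$. At each weight two point, $\W_\ell\ip$ specialises onto the Whittaker
model of $\pi_{x,\ell}$.

(W2) For $\ell\notin S$, the module $\W_\ell$ is generated by the spherical
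function $w_\ell$ with $w_\ell(1)=1$.

\subsection{Globalisation}
Let $\W\subset\Wh(T)$ be spanned by the products of elements of the $\W_\ell$,
almost all equal to $w_\ell$. Let $\W_S$ be spanned by those products whose factor
at every $\ell\notin S$ is $w_\ell$. Then $\Pi(\rho^\diamond)$ and $\Pi_S$ are
defined as the saturations, in $\Wh(\Pi_p)$, of $\W\cdot\Pi_p$ and $\W_S\cdot\Pi_p$.

\begin{lemm}\label{span}
$\Pi(\rho^\diamond)$ is spanned by the translates of $\Pi_S$ under the $\G(\Q_\ell)$,
$\ell\notin S$.
\end{lemm}
\begin{proof}
We must show that this span is saturated. Let $\ell\notin S$, and restrict functions
to $\dia{\Q_\ell^*}$. This is injective on $\W_\ell$, since it is so at each
$x\in\ZZ$. By the Iwasawa decomposition, $w_\ell$ generates $\W_\ell$ under
$\P(\Q_\ell)$. The sequence $s_n=w_\ell(\dia{\ell^n})$ satisfies the Hecke
recurrence, and $s_ns_{n+2}-s_{n+1}^2$ is a unit for $n\ge0$. Hence $\W_\ell$ is the
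direct sum of $Tw_\ell$, of $T\dia\ell w_\ell$, and of the module
$\bigoplus_{n\in\Z}\Z[\bmu_{\ell^\infty}]\otimes T$ of compactly supported functions.

It follows that, for every $T$-module $Y$, the module $\W_\ell\otimes_TY$ injects
into the functions on $\Q_\ell^*$ with values in $\Z[\bmu_{\ell^\infty}]\otimes Y$.
Apply this successively at the primes outside $S$, starting from $Y=\Pi_S/\varpi$.
We find that $(\bigotimes'_{\ell\notin S}\W_\ell)\otimes_T\Pi_S\to\Wh(\Pi_p)$ is
injective mod $\varpi$, so its image is saturated.
\end{proof}

Map $\mathscr R$ to $\tA^+$ by Teichm\"uller lifts. For
$w\in\rho\otimes_T\Wh(\Pi_p)$, write $w(1)=\sum r_i\otimes m_i$, where the $r_i$
belong to a $\Z$-basis of $\mathscr R$, and put
$$\kappa_\Pi(w)=\sum\nolimits_ir_i\,\beta(m_i)\in\O\otimes\Am .$$
The relations \eqref{kir} are immediate from the definitions.

\begin{lemm}\label{normPi}
Let $\mathbb H$ be $\P$ or $\G$. Then
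$\sup_{g\in G_\Q\times\mathbb H(\A_f)}|\kappa_\Pi(gw)|
=\sup_{h\in\mathbb H(\A^p)}|w(h)|$.
\end{lemm}
\begin{proof}
The inequality $\le$ is clear. For the other we may translate and scale, and so
assume that $|w(1)|=1$. By \eqref{beta}, there is $\sigma\in G_\Q$ such that some
$\beta(\sigma m_i)$ is nonzero mod $\varpi$. For $a\in\prod_{\ell\ne p}\Z_\ell^*$ we
have $\kappa_\Pi((\sigma,\dia a)w)=\sum\sigma_a(r_i)\beta(\sigma m_i)$. As
$\mathscr R$ is unramified at $p$, the functions $a\mapsto\sigma_a(r_i)$ are linearly
independent over $\overline\F_p$. So this sum has norm $1$ for some $a$.
\end{proof}

\part{The factorisation of completed cohomology}

\section{Kummer theory at the cusp}\label{kum}
In this section we define $\kappa_H$ and relate it to $q$-expansions.

\subsection{Power series}
The Artin--Hasse decomposition is an isomorphism
$$1+u\O_C[[u]]\overset\sim\to\prod_{(i,p)=1}W(\O_C),\quad h\mapsto(w_i(h))_i,\qquad
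\log h=\sum_{(i,p)=1}\sum_{j\ge0}p^{-j}\mathrm{gh}_j(w_i(h))\,u^{ip^j}.$$
If $u=q^{1/M}$ and $M=ip^r$ with $(i,p)=1$, put $\kappa(h)=\varphi^rw_i(h)\in\Am$. By
\S\,\ref{per}, this element is characterised by
\begin{equation}\label{log}
\res\varphi^j\kappa(h)=\text{the coefficient of $q^{p^j}$ in $\log h$}\qquad(j\in\Z).
\end{equation}
In particular it does not depend on $M$.

\begin{lemm}\label{root}
If $\kappa(h(q^a))\in p\Am$ for all $a\in\Q_+^*$, then $h$ is a $p$-th power in
$1+u\O_C[[u]]$.
\end{lemm}
\begin{proof}
For $a=M/i$ we have $\kappa(h(q^a))=w_i(h)$, and $W(\O_C)$ is saturated in $\Am$.
\end{proof}

\subsection{Cohomology classes}\label{tate}
Let $F$ be a local field of characteristic $0$ and residue characteristic $\ell$,
containing $\bmu_M$, and let $u=q^{1/M}$. The Tate curve maps the spectrum of
$\O_F[[u]][\frac1\ell]$ to $X(M)$. This ring is principal, with unit group
$F^*\times(1+u\O_F[[u]])$.

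Take $\ell=p$. A class $c\in H^1(Y(M)_{\Qb},\bmu_{p^n})$ is defined over some $F$.
There it pulls back to the Kummer class of a constant times $u^mh$, with
$h\in1+u\O_F[[u]]$. The series $h$ is well defined modulo $p^n$-th powers in
$1+u\O_C[[u]]$, and we put $\kappa(c)=\kappa(h)$ mod $p^n$. Trivialising $\Z_p(1)$ by
$\varepsilon$ and passing to the limit, we obtain
$$\kappa_H:\wH\to\O\otimes\Am .$$
The elements $\tilde\sigma$, $\dia p$ and $n(b)$ act on $h$ through its coefficients,
by $q\mapsto q^{1/p}$, and by $q^i\mapsto\e(bi)q^i$. So \eqref{log} and \eqref{res}
show that $\kappa_H$ is a Kirillov functional; the factor $\cyc_p^{-1}$ of
\eqref{res} is absorbed by the Tate twist.

\subsection{The Hodge--Tate map}
Let $\mathscr T$ be the Tate module of the universal elliptic curve, and let
$c\in H^1(Y(M)_{\Qb},(\mathrm{Sym}^k\mathscr T)(1))$. On the tower, $\mathscr T$ has a
tautological section $e$ which restricts to $\varepsilon$ on the Tate curve. Pairing
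$k$ times with $e$ turns $c$ into the highest weight vector $c^+\in\wH$ attached to
$c$. On the other hand, the maps $\mathscr T\to\omega\otimes\widehat\O$ and
$H^1(\omega^k\otimes\widehat\O(1))\to H^0(\omega^k\otimes\Omega^1)$ turn $c$ into a
form $\HT(c)$ of weight $k+2$.

\begin{prop}\label{HT}
$\res\kappa_H(c^+)$ is the coefficient of $q$ in the expansion of $\HT(c)$.
\end{prop}
\begin{proof}
On the punctured disc at the cusp, $e$ exists in finite level. So $c^+$ restricts
there to a class in $H^1(\Z_p(1))$. This is the Kummer class of some $u^mh$, with
$m\in\Z_p$ and $h\in1+u\O_C[[u]]$, and $\kappa_H(c^+)=\kappa(h)$. On the Tate curve,
$\mathscr T\to\omega\otimes\widehat\O$ is the pairing with $e$ times the canonical
differential. The map $H^1(\widehat\O(1))\to H^0(\Omega^1)$ sends the Kummer class of
a unit $f$ to $df/f$ \cite[\S\,3]{Sc}. Hence $\HT(c)$ has expansion
$d\log(u^mh)$, and \eqref{log} concludes.
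\end{proof}

\section{A $q$-expansion principle}\label{qexp}
The aim of this section is the following statement.

\begin{theo}\label{normH}
If $N\mid N'$ and $c\in\wH(N')_\m$, then
$|c|=\sup_{g\in G_\Q\times\P(\A_f)}|\kappa_H(gc)|$.
\end{theo}

\subsection{An upper bound}
Let $\lambda$ be Legendre's function, so that
$\lambda/16\in q^{1/2}+q\Z[[q^{1/2}]]$. Let $\mathbb D$ be the complex unit disc. We
use two classical theorems.

\pt (Landau) If $g:\mathbb D\to\mathbb D$ is holomorphic, $g(0)=0$ and
$|g'(0)|>2r/(1+r^2)$ with $r<1$, then $g$ is injective on $|z|\le r$.

\pt (Schottky) If $\Phi$ is holomorphic on $\mathbb D$, omits $\pm1$ and vanishes at
$0$, then $\log|\Phi(z)|\le C_0/(1-|z|)$ for an absolute constant $C_0$.

\begin{lemm}\label{upper}
Let $4\mid M$, and let $X'\to X(M)^0$ be a connected \'etale covering over $\Qb$. Let
$f_1,\dots,f_m$ be functions on $X'$, integral over $\Qb[\lambda]$ and linearly
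independent over $\Qb(\lambda)$. Suppose that their expansions at one point above
$\infty$ lie in $\O_F[[q^{1/M}]]$, for a number field $F$. Then $m=O(M^9)$, with an
absolute constant.
\end{lemm}
\begin{proof}
Put $n=M/2$ and $u=q^{1/M}=e^{\pi i\tau/n}$. The function $y=\lambda^{1/n}$ is
holomorphic for $u\in\mathbb D$ and omits $\bmu_n$. So $y=\Phi\circ g$, where
$\Phi:\mathbb D\to\C\smallsetminus\bmu_n$ is the universal covering and
$g:\mathbb D\to\mathbb D$, with $\Phi(0)=g(0)=0$ and $g'(0)\neq0$.

\pt \emph{The map $g$ is not injective.} Let $\gamma\tau=\tau/(2\tau+1)$, an element
of $\Gamma(2)$. It multiplies $y$ by an element of $\bmu_n$. Hence $g(u(\gamma\tau))$
is the image of $g(u(\tau))$ under a fixed automorphism of $\mathbb D$, and so has
period $M$ in $\tau$. Take $\tau=-\frac12\mp n+in$, so that
$\gamma\tau=\frac12+\frac{\pm1+i}{8n}$. We obtain two distinct points of modulus
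$e^{-\pi/8n^2}$ at which $g$ takes the same value. By Landau's theorem,
$$|g'(0)|\le1/R,\qquad R=\cosh(\pi/8n^2),\qquad 1/\log R=O(M^4).$$
Put $s=R^{-1/2}$ and $B=\max(1,\sup_{|z|=s}|\Phi(z)|^n)$. As $n$ is even, Schottky's
theorem gives $\log B=O(M^5)$.

\pt \emph{The $f_i$ converge in the variable $z=g(u)$.} Over the $\lambda$-line, $X'$
is ramified only above $0,1,\infty$, with index $n$ above $0$. The same holds for its
Galois conjugates. So, for each $\sigma:F\to\C$, the series $\sigma f_i$ is an
algebraic function of $y$ with no pole or branch point over $\C\smallsetminus\bmu_n$.
By the monodromy theorem, it is a holomorphic function of $z\in\mathbb D$.

\pt \emph{A determinant.} Let $d\ge1$. The $md$ series $f_i\cdot(\lambda/16)^k$, for
$0\le k<d$, are linearly independent. The nonzero elements of their span therefore
have $md$ distinct orders of vanishing $o_1<\dots<o_{md}$, and
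$o=\sum o_a\ge md(md-1)/2$. The determinant $\Delta$ of the coefficients of the
$u^{o_a}$ in these series is a nonzero element of $\O_F$. Choose $\sigma$ with
$|\sigma\Delta|\ge1$.

An echelon basis shows that $\sigma\Delta$ is $g'(0)^o$ times the analogous
determinant in the variable $z$. Cauchy's inequality on $|z|=s$ gives
$$1\le R^{-o}\,(md)!\,(C_1B^d)^{md}\,s^{-o}=(md)!\,(C_1B^d)^{md}R^{-o/2},$$
where $C_1$ does not depend on $d$. Take logarithms, divide by $d^2$ and let
$d\to\infty$. We get $m\le4\log B/\log R=O(M^9)$.
\end{proof}

\subsection{A lower bound}
Let $\NN\subset\varinjlim_MH^1(X(M)_{\Qb},\F_p)$ be the subspace of those $c$ with
$\kappa_H(gc)=0$ in $\Am/p$ for all $g\in G_\Q\times\P(\A_f)$.

\begin{prop}\label{ker}
For every $\ell\ne p$, the group $\mathbf{SL}_2(\Q_\ell)$ acts trivially on $\NN$.
\end{prop}
\begin{proof}
Let $\mathscr F$ be the union of the function fields of the $X(M)^0$. Restriction to
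the neutral component and Kummer theory map $\NN$ onto a subgroup $\NN^0$ of
$\mathscr F^*/\mathscr F^{*p}$. This subgroup is stable under Galois conjugation of
$q$-expansions, and under $\tau\mapsto a\tau+b$ for $a\in\Q_+^*$ and $b\in\Q$. For
$4\mid M$, let $\NN^0_M\subset\NN^0$ consist of the classes represented by a function
$f$ on $X(M)^0$ whose divisor is divisible by $p$.

\pt \emph{We have $|\NN_M^0|=O(M^9)$.} Let $f$ be such a function, scaled so that its
expansion in $u=q^{1/M}$ has leading coefficient $1$. Let $F\supset\Q(\bmu_M)$ be a
number field over which $f$ is defined. Let $f^{1/p}\in F((u))$ be the root with
leading coefficient $1$, and let $v$ be a finite place of $F$. By \S\,\ref{tate} we
have $f=g^ph$, with $g\in\operatorname{Frac}\O_v[[u]]$ and $h\in1+u\O_v[[u]]$.

We claim that $h^{1/p}\in\O_v[[u]]$. For $v\nmid p$, this follows from the binomial
series. For $v\mid p$, it is lemma~\ref{root}, applied to the conjugate of $f$ that
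corresponds to $v$. So $f^{1/p}\in\operatorname{Frac}\O_v[[u]]$ for every $v$.

Now let $f_1,\dots,f_r$ represent a basis of $\NN^0_M$. Their $p$-th roots define a
connected \'etale covering of $X(M)^0$. The $p^r$ monomials $\prod f_i^{a_i/p}$, for
$0\le a_i<p$, are linearly independent over $\mathscr F$. Multiply each by a nonzero
element of $\Z[\lambda/16]$ so as to make it integral over $\Z[\lambda/16]$. The rings
$\O_v[[u]]$ are integrally closed, so the resulting functions have expansions in
$\O_F[[u]]$. Lemma~\ref{upper} gives $p^r=O(M^9)$.

\pt \emph{The group $\U(\Q_\ell)$ acts trivially on $\NN$.} Suppose that it moves a
class of level $M$, with $4\mid M$. After translating by $\dia{\widehat\Z^*}$, we may
assume that it moves its restriction $f\in\NN^0_M$. On classes of level $M$ the group
$\U(\Q_\ell)$ acts through $\Q_\ell/M\Z_\ell=M\Z[\frac1\ell]/M\Z$. Hence
$f(\tau+M/\ell^a)\ne f(\tau)$ in $\NN^0$ for some $a$.

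For $n>a$, the class $f(\tau/\ell^n)$ lies in $\NN^0_{M\ell^n}$. The automorphism
$\tau\mapsto\tau+M$ of this $\F_p$-vector space has order dividing $\ell^n$, and its
$\ell^{n-a}$-th power moves $f(\tau/\ell^n)$. So it has an eigenvalue in
$\overline\F_p$ of order divisible by $\ell^{n-a}$. The dimension of $\NN^0_{M\ell^n}$
is therefore at least the order of $p$ modulo $\ell^{n-a}$, which is
$\gg\ell^n$. By the first point this dimension is $O(n)$, a contradiction.

\pt A smooth vector fixed by $\U(\Q_\ell)$ is fixed by $\mathbf{SL}_2(\Q_\ell)$.
\end{proof}

\subsection{Proof of th.\,\ref{normH}}
If the theorem fails, the reduction of $\wH(N')_\m$ contains a nonzero element of
$k_L\otimes\NN$. By prop.\,\ref{ker}, for $\ell\nmid N'p$ the operators $T_\ell$ and
$S_\ell$ act on it as $(\ell+1)\dia\ell$ and $\dia{\ell^2}$. So
$T_\ell^2-(\ell+1)^2S_\ell\in\m$. By \v Cebotarev's theorem, every element of the
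normal subgroup $J=\overline\rho(G_{\Q(\bmu_p)})$ has a repeated eigenvalue. The
projective image of $J$ is then a $p$-group. If it is nontrivial, $J$ has a unique
stable line, which is stable under $G_\Q$. If it is trivial, the projective image of
$\overline\rho$ is cyclic. Either way $\overline\rho$ is reducible over
$\overline k_L$, contrary to the hypothesis.\qed

\section{The factorisation}\label{fact}
In this section we prove th.\,\ref{A}. Uniqueness follows from th.\,\ref{normH}.

\subsection{The points of $\ZZ$}
For $x\in\ZZ$, put $E_x=\rho\otimes_T\W\cdot\pi_{x,p}$, a subspace of
$\rho\otimes_T\Pi(\rho^\diamond)\ip$. By (W1) and (C3), it is isomorphic to
$H_x=\rho_x\otimes\pi_x$. By lemma~\ref{normPi} and th.\,\ref{normH}, $\kappa_\Pi$ is
nonzero on $E_x$ and $\kappa_H$ is nonzero on $H_x$. By lemma~\ref{one}, the
isomorphism $j_x:H_x\to E_x$ can be scaled so that $\kappa_\Pi\circ j_x=\kappa_H$.

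On both sides, the norm of $v$ is the supremum of the $|\kappa(gv)|$ for
$g\in G_\Q\times\G(\A_f)$. Hence the sum of the $j_x$ is an \emph{isometry}
$$j:\textstyle\bigoplus_{\ZZ}H_x\to\sum_{\ZZ}E_x .$$
It extends to the completions, and by lemma~\ref{dense} it is then defined on
$H^1[\rho]$. It is equivariant and satisfies $\kappa_\Pi\circ j=\kappa_H$. It remains
to find its image.

\subsection{Admissibility of $\Pi_p$}\label{adm}
For $x\in\ZZ$, let $w'_x$ be the Whittaker function of
$\bigotimes'_{\ell\neq p}\pi_{x,\ell}$ whose Kirillov function is
$\mathbf 1_{\Z_\ell^*}$ for $\ell\mid N$, and the normalised spherical one for
$\ell\notin S$. At each $\ell\mid N$, it is obtained from the new vector by a
polynomial of degree $\le2$ in $\dia{\ell^{-1}}$. The conductors are bounded, so all
the $w'_x$ are fixed by one group $K(N_1)$, where $N_1$ is a power of $N$. On
$\P(\A^p)$ they are the specialisations of a single $T$-valued function, with value
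$1$ at $1$.

Let $v=\sum v_x$ be a finite sum with $v_x\in\pi_{x,p}$, and put $w'v=\sum w'_xv_x$.
Let $e_1$ be a basis vector of $\rho$. By th.\,\ref{normH}, the norm of
$j^{-1}(e_1\otimes w'v)$ can be computed with $\P$ alone. By lemma~\ref{normPi} it
therefore equals $|v|$. With lemma~\ref{pip}\,(ii), this embeds $\Pi_p\ip$
isometrically and equivariantly in $\wH(N_1)_\m\ip$. So $\Pi_p\ip$ is admissible.

\subsection{The image of $j$}
Let $H_S$ be the $\G(\Q_S)$-module generated by $\wH(N)_\m$. Let $K=K(N')$, where $N'$
is a power of $N$. The pro-order of $K\cap\G(\Q_S)$ is prime to $p$, so we may average
over this group.

\pt \emph{The space $\rho\otimes_T\Pi_S^K\ip$ is the completion of $\sum E_x^K$.} Let
$w_1,\dots,w_n$ generate $\W_S^K$. Then $\Pi_S^K\ip$ is the image of $\Pi_p\ip^n$ under
$(v_a)\mapsto\sum w_av_a$. By lemma~\ref{pip}\,(ii), $\sum E_x^K$ is dense.

The coordinates of the vectors $(w_a(g))_a$ in a basis of $\mathscr R$ span a submodule
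of $T^n$, and this submodule is finitely generated. So $|\sum w_av_a|$ is the maximum
of the norms of finitely many $T$-linear forms in $(v_a)$. Thus $\Pi_S^K\ip$ is
isometric to the image of a morphism of admissible Banach representations. Such an
image is closed \cite{ST}.

\pt \emph{The module $H_S^K$ is saturated in $\wH$, and $H_S^K\ip$ is the completion of
$\sum H_x^K$.} Let $n\geq1$. In a smooth representation of $\G(\Q_\ell)$ over
$\Z[\frac1\ell]$, the submodule generated by the vectors fixed by
$1+\ell^n\mathbf M_2(\Z_\ell)$ is a functorial direct summand; this is the
decomposition by depth \cite[appendix]{Da}. Hence $H_S^K$ is a direct summand of
$\wH(N')_\m$, so it is closed and saturated. The space $H_S^K\ip$ contains the
$H_x^K$, because $\pi_x$ is irreducible. Their sum is dense, by lemma~\ref{dense},
translation and averaging.

\smallskip
It follows that $j$ is an isomorphism from $H_S$ onto $\rho\otimes_T\Pi_S$. Translating
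at the primes outside $S$ and using lemma~\ref{span}, we get
$j(H^1[\rho])=\rho\otimes_T\Pi(\rho^\diamond)$. Take $\iota=j^{-1}$.\qed

\begin{rema}\label{extra}
The proof also shows that $\sum_{\ZZ}\pi_{x,S}$ is dense in $\Pi_S\ip$, where
$\pi_{x,S}=\W_S\cdot\pi_{x,p}$. It shows too that $v\mapsto w'v$ extends to a
$T[\G(\Q_p)]$-linear isometry $\Pi_p\to\Pi_S$.
\end{rema}

\part{The factorisation of the Beilinson--Kato system}

\section{Modular symbols and Kato's elements}\label{symb}
In this section we define the objects of th.\,\ref{B} and compare them at a point of
$\ZZ$. From now on $p\neq2$.

\subsection{The symbol $(0,\infty)$}
Let $M$ run through the integers whose prime factors lie in $S$, and put
$$\widetilde H_1=\varprojlim\nolimits_MH_1(X(M)(\C),\text{cusps};\O)
=\varprojlim\nolimits_MH^1(Y(M)_{\Qb},\O(1)).$$
Let $\delta=(0,\infty)\in\widetilde H_1$ be the path from $0$ to $\infty$ on the
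neutral component. By Manin's theorem \cite{Ma}, $\O[\G(\Z_S)]\delta$ is dense in
$\widetilde H_1$. Put $\MM=\Pi_S^*=\Hom_\O(\Pi_S,\O)$. By \S\,\ref{fact},
$\widetilde H_1$ surjects onto $H_S^*=\rho^\diamond\otimes_T\MM$.

For $\gamma\in\rho$, consider the linear form
$\mu_\gamma(v)=\delta(\iota(\gamma\otimes w'v))$ on $\Pi_p$. The path $\delta$ is fixed
by $\dia p\in\G(\Q)_+$, and $w'$ is fixed by the part of $\dia p$ away from $p$. So
$\mu_\gamma$ is invariant under $\dia p\in\G(\Q_p)$. View it as an element of the
Pontryagin dual of $\Pi_\infty$, and pull it back along
$D(\rho^\vee)\to\Pi_\infty$. By the residue pairing, for which $\psi$ is adjoint to
$\varphi$, we obtain
$$(0,\infty)_{\rho,p}(\gamma)\in D(\rho(1))^{\psi=1}\cong
H^1(G_{\Q_p},\Lambda\wot\rho(1)).$$
The isomorphism is Fontaine's \cite[th.\,II.1.3]{CC}, \cite{De}; its sign is fixed in
prop.\,\ref{local}.

\subsection{The Beilinson--Kato system}
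There is a Galois-equivariant map $\widetilde H_1\to\Lambda\wot\widetilde H_1$ which, in
finite level, sends a class $y$ supported on $\sigma(X(M)^0)$ to $[\sigma]\otimes y$.
It sends $\delta$ to $1\otimes\delta$. It commutes with $g\in\G(\Z_S)$ if $g$ acts on
$\Lambda$ by $[\sigma_{\det g}]^{-1}$, and we always use this action. Thus
$B^{c,d}\delta$ is an element of $\Lambda\wot\widetilde H_1$.

Let $c,d>1$ be integers prime to $6Np$. The symbols
$\{{}_dg_{1/M,0},{}_cg_{0,1/M}\}$ of Siegel units are compatible under the norm
\cite[\S\,2]{Ka}. Their Chern classes define, through the map above, a class
$\zK^{c,d}\in H^1_\Iw(\widetilde H_1(1))$, which is fixed by $\dia{-1}$. We keep the
same names for the images of $\delta$ and $\zK^{c,d}$ under
$\widetilde H_1\to\rho^\diamond\otimes_T\MM$.

\subsection{Kato's theorems}
Let $V$ be a Tate twist of the representation of a newform of weight $\ge2$,
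unramified outside $S$. Kato defines a linear map $\z_V:V\to H^1_\Iw(V(1))$,
compatible with Tate twists \cite[th.\,12.5]{Ka}. We remove from it the Euler factors
at $S$, and extend it $\Lambda$-linearly. We use three properties.

\smallskip
(K1) $H^1_\Iw(V(1))$ is torsion-free of rank one over $\Lambda\ip$, with
coefficients in the field of $V$. It is detected by the dual exponentials at finite
layers, so $\loc_p$ is injective on it \cite[th.\,12.4, 12.5, 13.5]{Ka}.

(K2) Let $V=\rho_x$ with $x$ of weight two. Let $f=\sum a_nq^n$ be the newform of
$\pi_x$, and let $\omega$ be the corresponding basis of $\mathrm{Fil}^1V_{\rm dR}$. For
an Iwasawa class $y$ of $V(1)$, write $e_n(y)\,\omega$ for the dual exponential of its
image in $H^1(\Q_p(\bmu_{p^n}),V(1))$. Let $\chi$ be a character of $(\Z/p^n)^*$, with
$n\geq1$, and put $\pm=\chi(-1)$. If $\gamma$ lies in the Betti realisation of $V$ and
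$\gamma^\pm=\Omega\,\omega^\pm$, then \cite[th.\,12.5]{Ka}
$$\textstyle\sum_a\chi(a)\,\sigma_a\big(e_n(\z_V\gamma)\big)=\Omega\,L^S(f,\chi,1).$$

(K3) Let $x$ be classical and $v\in\pi^{\rm alg}_{x,S}$. Evaluation on
$\rho_x\otimes v$ gives a map $\langle\ ,v\rangle:\widetilde H_1\to\rho_x^*$, and
$$\langle\zK^{c,d},v\rangle=\z_{\rho_x^*}\big(\langle B^{c,d}\delta,v\rangle\big).$$

\smallskip
The last relation is the one by which Kato constructs $\z_V$ \cite[13.9--13.10]{Ka}.
On $Y(M)$, the dual exponentials of its left side are given by his reciprocity law and
his zeta value formula \cite[th.\,9.5, 4.6]{Ka}. They agree with those of the right
side, given by \cite[th.\,12.5]{Ka}, and (K1) applies. This is written out in full level
in \cite[\S\S\,3.1--3.2]{Na}.

\subsection{Comparison in weight two}
Let $x\in\ZZ$ and $V=\rho_x$. We need two local results.

\smallskip
(R1) Let $\mu\in\Pi_p(V^*)^*$ be invariant under $\dia p$, with Iwasawa class $y$. Let
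$v$ be a smooth vector whose Kirillov function
$a\mapsto\res(\dia av)\in V^*\otimes C$ is supported in $\Z_p^*$. Then, for $n$ large
and with a universal sign,
$$\mu(v)=\pm\mathrm{Tr}_{\Q_p(\bmu_{p^n})/\Q_p}
\big(e_n(y)\,\langle\theta(\omega/t),\res v\rangle\big).$$
Indeed, \cite[prop.\,VI.5.12]{C2} computes $\mu(v)$ as a sum of residues at the
primitive $p^n$-th roots of unity, and \cite[th.\,IV.2.1]{CC} identifies the value of
$y$ there with its dual exponential.

(R2) A local Iwasawa class of $V(1)$ with $e_n(y)=0$ for all $n$ is zero. This is
Berger's theorem on universal norms \cite{Be}, as $V(1)$ is absolutely irreducible at
$p$, with weights $0$ and $1$.

\begin{prop}\label{local}
There is a choice of sign in Fontaine's isomorphism, independent of all data, for which
$(0,\infty)_{\rho,p}$ specialises to $\loc_p\circ\,\z_{\rho_x}$ at every $x\in\ZZ$.
\end{prop}
\begin{proof}
Let $v\in\pi_{x,p}$, and write $\iota(\gamma\otimes w'v)=\gamma\otimes\tilde v$ with
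$\tilde v\in\pi_x$. The $q$-expansions of the forms $\omega\otimes\tilde v$ give a
Kirillov model of $\pi_x$. So, for any $\chi$, we can choose $v$ (after extension of
scalars) such that
$$\omega\otimes\tilde v=\sum\nolimits_{(n,Np)=1}\chi(n)a_nq^n\,\tfrac{dq}q ,$$
the Kirillov function of $\tilde v$ at $p$ being $\chi\mathbf 1_{\Z_p^*}$.

Write $\HT(\gamma)=\eta(\gamma)\omega$, with $\eta\in V^*\otimes C$. By
prop.\,\ref{HT} and the identity $\kappa_H\circ\iota=\kappa_\Pi$, we have
$\res(\dia av)=\chi(a)\mathbf 1_{\Z_p^*}(a)\,\eta$. The de Rham comparison induces the
Hodge--Tate one, so $\langle\theta(\omega/t),\eta\rangle$ is a universal sign. Let $y$
be the specialisation of $(0,\infty)_{\rho,p}(\gamma)$. Then (R1) reads
$$\textstyle\sum_a\chi(a)\sigma_a(e_n(y))=\pm\,\delta(\gamma\otimes\tilde v).$$

Now take $\gamma$ as in (K2). The path $\delta$ is fixed by the product of complex
conjugation and $\dia{-1}$, so only the $\chi(-1)$-part of $\gamma$ contributes. Hence
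$$\delta(\gamma\otimes\tilde v)=\Omega\int_0^{i\infty}\omega\otimes\tilde v
=-\Omega\,L^S(f,\chi,1).$$
Comparing with (K2), we see that $y$ and $\loc_p\z_V\gamma$ have the same dual
exponentials, up to a universal sign. We conclude by (R2).
\end{proof}

\section{Interpolation and factorisation}\label{glue}
In this section we prove th.\,\ref{B}.

\subsection{Notation}
Put $A=\Lambda\wot T$, a finite product of rings $T[[X]]$, and
$\Lambda_x=\Lambda\otimes L_x$. The complex
$\mathrm R\Gamma(G_{\Q,S},\Lambda\wot\rho^\diamond(1))$ is perfect and compatible with
base change \cite[\S\,4.2]{Ne}. It is concentrated in degrees $1$ and $2$, because
$p\neq2$ and $\overline\rho$ is irreducible. Write it as $A^a\to A^b$. For a compact
$T$-module $Y$, we then have functorially
$$H^1_\Iw(\rho^\diamond(1)\wot_TY)=\ker\big((\Lambda\wot Y)^a\to(\Lambda\wot Y)^b\big).$$
Choose a basis $e_1,e_2$ of $\rho^\diamond$ and write
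$\delta=e_1\otimes\delta_1+e_2\otimes\delta_2$, with $\delta_j\in\MM$.

\subsection{Two test vectors}
Choose $z\in D(\rho^\diamond)$ whose reduction mod $\m$ is not in $\widetilde D^+$. As
$\rho^\vee=\rho^\diamond\otimes_TT^\vee$, multiplication by $z$ gives a map
$T^\vee\to D(\rho^\vee)\to\Pi_\infty$. By lemma~\ref{pip}\,(i) it is nonzero on the
socle of $T^\vee$, hence injective. Dualising and using rem.\,\ref{extra}, we obtain a
continuous $T$-linear surjection $\xi:\MM\to\Pi_p^*\to T$. At $x\in\ZZ$, it is
evaluation on $w'z(x)$, a vector in the closure of $\pi_{x,S}$.

By Manin's theorem there are $r_1,r_2\in\O[\G(\Z_S)]$ such that, with
$\xi_i=\xi\circ r_i$, the matrix $(\xi_i(\delta_j))$ is the identity mod $\m$. Modulo
$\m$, the $\xi_i$ are invariant under an open subgroup of $\G(\Z_S)$. Take $c>1$ close
enough to $1$ in $\Z_S^*$, and let $\alpha_{ij}\in A$ be the value of $\xi_i$ on the
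$j$-th coordinate of $B^{c,c}\delta$. Then
$$\alpha\equiv(1-[\sigma_c]^{-1})^2\cdot\mathrm{Id}\pmod{\m A}.$$
So $\det\alpha$ is nonzero mod $\m$ on each factor of $A$. By Weierstrass preparation,
it is not a zero divisor in $A$ or in any $\Lambda_x$, and $A/\det\alpha$ is finite and
free over $T$. By lemma~\ref{dense},
\begin{equation}\label{inj}
A/\det\alpha\hookrightarrow\textstyle\prod_{x\in\ZZ}\Lambda_x/\det\alpha(x).
\end{equation}

\subsection{Proof of th.\,\ref{B}}
\pt \emph{Construction of $\z_{\rho^\diamond}$.} Put $y_i=\xi_i(\zK^{c,c})\in A^a$. For
$x\in\ZZ$, the relation (K3) extends by continuity to the closure of $\pi_{x,S}$. It
gives
$$y_i(x)=\sum\nolimits_j\alpha_{ij}(x)\,\z_{\rho_x^*}(e_j).$$
Multiply by the adjugate of $\alpha$ and apply \eqref{inj}. We find that
$\alpha^{-1}y$ has coordinates in $A$. Its two entries lie in the kernel of
$A^a\to A^b$, since the $y_i$ do. We define $\z_{\rho^\diamond}(e_j)$ to be the $j$-th
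entry. It specialises to $\z_{\rho_x^*}(e_j)$ for $x\in\ZZ$.

\pt \emph{Proof of} (iii). The elements $\zK^{c,d}$ and
$(\z_{\rho^\diamond}\otimes1)(B^{c,d}\delta)$ of $(\Lambda\wot\MM)^a$ agree on each
$\pi_{x,S}$, for $x\in\ZZ$, by (K3). By rem.\,\ref{extra} they are equal. Now apply
$B_\infty$, which fixes $\zK^{c,d}$.

\pt \emph{Proof of} (ii). Let $x$ be any classical point. By the identity just proved
and (K3), the difference $\z_{\rho^\diamond}(x)-\z_{\rho_x^*}$ kills
$\langle B^{c,d}\delta,v\rangle$ for all $v\in\pi_{x,S}^{\rm alg}$. Take for $v$ an
eigenvector of a small open subgroup of the diagonal torus, and take $c,d$ close to $1$.
Then $\langle B^{c,d}\delta,v\rangle$ is $\langle\delta,v\rangle$ times a
non-zero-divisor of $\Lambda_x$. By (K1), the difference kills $\langle\delta,v\rangle$.

Such vectors $v$ span $\pi_{x,S}^{\rm alg}$. The $\langle\delta,v\rangle$ span
$\rho_x^*$: otherwise $\delta$ would vanish on a nonzero $\G(\Z_S)$-stable subspace
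$\gamma\otimes\pi_{x,S}^{\rm alg}$, contradicting Manin's theorem. So (ii) holds for
$\rho^\diamond$.

Poincar\'e duality and twisting by the cyclotomic character identify $T$ with another
local factor of the Hecke algebra of $\wH(N)$, whose Galois representation is
$\rho^\diamond$. Exchanging the roles of $\rho$ and $\rho^\diamond$, we obtain $\z_\rho$
and (ii).

\pt \emph{Proof of} (i). By (ii) and prop.\,\ref{local}, the maps
$\loc_p\circ\,\z_\rho$ and $(0,\infty)_{\rho,p}$ agree at every $x\in\ZZ$. By
lemma~\ref{dense}, $D(\rho(1))$ injects into $\prod_{\ZZ}D(\rho_x(1))$, so they are
equal. Likewise $H^1_\Iw(\rho(1))$ injects into $\prod_{\ZZ}H^1_\Iw(\rho_x(1))$. So
$\loc_p$ is injective on it by (K1), which gives uniqueness.\qed

\end{document}
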